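# The Kostrikin–Šafarevič Conjecture for Large Lie Algebras in Characteristic Three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, apart from algebras of bounded dimension, every restricted simple Lie algebra over an algebraically closed field of characteristic 3 is classical or of Cartan type.

## Introduction

This paper is devoted to the following result.

**Main Theorem.** *There is an integer $N$ with the following property. Let $L$ be a finite-dimensional Lie algebra over an algebraically closed field $F$ of characteristic 3. Assume that:*

(a) *$L$ is simple;*

(b) *$L$ is restricted;*

(c) *$\dim L>N$.*

*Then $L$ is isomorphic to one of the following:*

(1) *a classical algebra $\mathfrak{psl}_n$, $\mathfrak{so}_n$ or $\mathfrak{sp}_{2n}$;*

(2) *a Cartan type algebra $W(n;\underline1)$, $S(n;\underline1)^{(1)}$, $H(2n;\underline1)^{(2)}$ or $K(2n+1;\underline1)^{(1)}$.*

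In 1966 Kostrikin and Šafarevič [KS] conjectured that for $p>5$ every restricted simple Lie algebra is classical or of Cartan type. Block and Wilson [BW] proved this for $p>7$. The classification of all simple Lie algebras for $p>3$ was completed by Premet and Strade [PS2]. It relies on the Recognition Theorem of Kac, whose first full proof is due to Benkart, Gregory and Premet [BGP]. The introduction to [BGP] looks ahead to an analogue of the conjecture in characteristics 2 and 3.

In characteristic 3 there are many exceptional algebras, found by Brown, Ermolaev, Frank, Kostrikin and Skryabin (see [St, Sec. 4.4] and [BKLLS]). Kostrikin's examples form a continuous family of restricted algebras, so bounded dimension cannot be improved to finiteness. Skryabin [Sk] classified the simple algebras of toral rank one, and recognition theorems are known under hypotheses on a grading [KO], [BKK], [GK]. The route followed for $p>3$ would next require the simple algebras of toral rank two, whose determination is Problem 1 of [PS1].

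Our proof avoids that problem. We work with a generic torus, so that a Galois group permutes the root spaces, and large rank then takes the place of a knowledge of the sections. We do not compute $N$, list the exceptions, or treat nonrestricted algebras.

Several ideas are borrowed. The Galois group is Farnsteiner's toral stabilizer [F], computed for Cartan type algebras in [BFS]. Toral switching is due to Winter. Lemma 3.1 is modelled on the Heisenberg estimates of [BW], and Proposition 3.2 adapts group-theoretic arguments of [IP] and [CD]. The passage to an algebraic group in Section 2.2 follows [BGP, Chap. 3]. The use of invariant differential forms in Chapter 5 goes back to Kac, Wilson, Kuznetsov and Skryabin.

Chapter 1 shows that the toral stabilizer gives rise to a form on the roots or contains a special linear group. Chapter 2 treats the first alternative. In the second, Chapter 3 constructs large triangulable ideals in the sections and introduces an invariant $d$. Chapter 4 bounds $\dim L$ in terms of $d$. Chapter 5 proves a recognition theorem, and Chapter 6 verifies its hypotheses when $d$ is large.

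## 1. Generic Tori

### 1.1. Notation and quoted results

Throughout, $L$ is restricted simple and $x^3$ means $x^{[3]}$. A subspace is *nil* if its elements are $p$-nilpotent. Let $r$ be the largest dimension of a torus of $L$. We use the elementary theory in [SF] and the following results.

* **(Q1)** [FV], [F], [BFS, Sec. 1]. The variety of toral bases of $r$-dimensional tori is smooth, and $GL_r(\mathbb F_3)$ permutes its components transitively.
* **(Q2)** [Sk, Thm. 6.5]. A simple Lie algebra of absolute toral rank one in characteristic 3 is $\mathfrak{sl}_2$ or $\mathfrak{psl}_3$.
* **(Q3)** [Bl]. A nonabelian minimal ideal of a Lie algebra has the form $\mathfrak s\otimes O_j$, with $\mathfrak s$ simple and $O_j=F[x_1,\dots,x_j]/(x_i^3)$. The algebra leaves no nonzero proper ideal of $O_j$ invariant.
* **(Q4)** [M]. An irreducible subgroup of $SL_r(\mathbb F_3)$ generated by transvections is $SL_r(\mathbb F_3)$ or a symplectic group $Sp_r(\mathbb F_3)$.
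* **(Q5)** [SF, Chap. 5]. A nilpotent restricted Lie algebra has exactly one irreducible restricted module for each character of its maximal torus. This module is induced from a one-dimensional module of a subalgebra.

By (Q2) we may assume $r\ge2$.

Fix a component $X$ in (Q1), with stabilizer $S$. A point of $X$ identifies the character group of its torus with $\Gamma=\mathbb F_3^r$. The weight spaces of a restricted module form vector bundles on $X$, so multiplicities are constant on $X$.

Replace $F$ by the algebraic closure of $F(X)$, and let $T$ be the torus at the generic point. This is harmless, since the existence of an isomorphism descends to the original field. Then:

* every $s\in S$ is induced by a semilinear automorphism of $L$ which normalizes $T$ and sends $L_\gamma$ to $L_{s\gamma}$;
* a closed condition, defined over the original field and satisfied by $T$, holds on all of $X$.

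We refer to these facts as *symmetry* and *genericity*.

Let $H$ be the centralizer of $T$, a nilpotent algebra. For $h\in H$, let $\gamma(h)$ be the value of $\gamma$ on the semisimple part of $h$. Let $V_\gamma$ be the irreducible restricted $H$-module of weight $\gamma$. Its kernel is the largest ideal of $H$ on which $\gamma$ vanishes. Put $\bar H=H/\bigcap_\gamma\ker V_\gamma$. The torus $T$ embeds in $\bar H$.

For a subset $C\subseteq\Gamma$, put $L(C)=\bigoplus_{\gamma\in C}L_\gamma$. For a subspace $\Lambda$, let $T_\Lambda$ be its annihilator in $T$. This torus is central in the *section* $L(\Lambda)$. We write $\langle\alpha\rangle=\mathbb F_3\alpha$, and
$$L(\alpha)=L(\langle\alpha\rangle),\quad T_\alpha=T_{\langle\alpha\rangle},\quad H_\alpha=[L_\alpha,L_{-\alpha}],\quad L^\alpha=L_{-\alpha}+H_\alpha+L_\alpha .$$
If $\Lambda\neq\Gamma$, the root spaces outside $\Lambda$ generate a nonzero ideal. Hence
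$$L(\Lambda)=\sum_{\beta,\gamma\notin\Lambda,\ \beta+\gamma\in\Lambda}[L_\beta,L_\gamma],\qquad H=\sum_{\beta\notin\Lambda}H_\beta. \tag{1.1}$$

### 1.2. One-sections

For $x\in L_\alpha$ we have $\alpha(x^3)=0$. Call a root $\alpha$ *solvable* if it vanishes on $H_\alpha$. In that case $L^\alpha$ is nilpotent, by the Engel–Jacobson theorem.

If $\alpha$ is not solvable, then $L^\alpha$ is perfect, and each ideal of $L^\alpha$ or of $L(\alpha)$ is either nilpotent or contains $L^\alpha$. So the quotient $\mathfrak s$ of $L^\alpha$ by its nilradical $N_\alpha$ is simple. By (Q2), its weight multiplicities are $(1,1,1)$ or $(3,1,3)$. For solvable $\alpha$ we put $N_\alpha=L^\alpha$.

Let $t\in T$ be toral with $\alpha(t)=1$, and let $x\in L_{\pm\alpha}$. Choose a power $q$ of 3 with $x^q\in T_\alpha$, and put
$$t(s)=t+sx+s^3x^3+\dots+s^{q/3}x^{q/3},\qquad T(s)=T_\alpha+Ft(s). \tag{1.2}$$
Since $t(s)^3=t(s)+s^qx^q$, the $T(s)$ form a connected family of $r$-dimensional tori. The span of the $t(s)$ contains $x$.

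**Lemma 1.1.** *Let $\alpha$ be a root, let $S_\alpha=\{g\in S\mid (g-1)\Gamma\subseteq\langle\alpha\rangle\}$, and let $\gamma\notin\langle\alpha\rangle$.*

(i) *If $\gamma(x^3)\ne0$ for some $x\in L_{\pm\alpha}$, then $S_\alpha$ contains a transvection moving $\gamma$.*

(ii) *If $\alpha$ is not solvable, then $S_\alpha$ contains a reflection sending $\alpha$ to $-\alpha$.*

(iii) *If $\gamma(x^3)=0$ for all $x\in L_{\pm\alpha}$, then some $\gamma+i\alpha$ vanishes on $H_\alpha$.*

(iv) *Every element of $\Gamma$ fixed by $S_\alpha$ vanishes on $H_\alpha$.*

**Proof.** (i) The element $t(s)+z$, with $z\in T_\alpha$, is toral when $z^3-z=-s^qx^q$. Applying $\gamma$ gives a connected Artin–Schreier cover of the $s$-line. Its monodromy yields the transvection.

(ii) Let $\mathfrak m$ be the restricted closure of $T+L^\alpha$. It maps onto $\mathfrak s$, with kernel nil modulo $T_\alpha$. The image of $t$ lies in a subalgebra $\mathfrak{sl}_2$, whose nonzero toral elements form an irreducible quadric. As $y$ runs over the preimage of this quadric, the tori $T_\alpha+Fy^q$ ($q$ large) form a connected family. Passing from $y=t$ to $y=-t$ gives the reflection.

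(iii) Let $M$ be an irreducible restricted $\mathfrak m$-module with weights in $\gamma+\langle\alpha\rangle$. We work with images in $\mathfrak{gl}(M)$. By genericity, the root vectors for all the tori (1.2) act nilpotently.

Suppose the image of $N_\alpha$ has a nonzero root vector. Inside it take a minimal nonzero graded ideal $A$ of the image of $L^\alpha$ that is generated, as an algebra, by root vectors. Then $[A,A]$ has weight zero. It therefore commutes with all root vectors and consists of scalars. Hence sums of nilpotent elements of $A$ are nilpotent. But $A$ is spanned by the spaces $[t(s),A]$, for varying $x$ and $s$, and these are spanned by root vectors for $T(s)$. Thus $A$ acts nilpotently, and $A=0$.

So $N_\alpha$ acts by scalars. If $L^\alpha$ acts as zero, we are done. Otherwise take images $x,w$ of vectors in $L_\alpha,L_{-\alpha}$ such that $h=[x,w]$ has $\alpha(h)=2$. They form an $\mathfrak{sl}_2$-triple with $x^3=w^3=0$, and $h-2t$ is a scalar. The element $w+sh-s^2x$ is a root vector for a torus (1.2), and its cube is the scalar $s^3(h^3-h)$. Thus $h^3=h$, which leaves three possibilities for $h$. The pairs $(x,w)$ form an irreducible variety, so $h$ does not depend on the pair. Therefore the image of $H_\alpha$ is $Fh$ with $h\in2t+\mathbb F_3$, as required.

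(iv) For multiples of $\alpha$ use (ii). If $\gamma\notin\langle\alpha\rangle$ is fixed, then some $\gamma+i\alpha$ vanishes on $H_\alpha$, by (i) and (iii). This suffices when $\alpha$ is solvable. Otherwise $i$ is unique, so by symmetry the reflection fixes $\gamma+i\alpha$, and $i=0$. ∎

### 1.3. The two alternatives

**Proposition 1.2.** *One of the following holds.*

(A) *There is a nondegenerate symmetric or alternating form on $\Gamma$ such that the semisimple parts of the elements of $H_\alpha$ lie in $Ft_\alpha$, where $\gamma(t_\alpha)=(\alpha,\gamma)$. In the symmetric case all root vectors are $p$-nilpotent, $(\alpha,\alpha)\ne0$ whenever $H_\alpha$ is not nil, and these roots are connected under nonorthogonality.*

(B) *$S\supseteq SL(\Gamma)$.*

**Proof.** Let $S'$ be generated by the $S_\alpha$. A proper invariant subspace $\Lambda$ is fixed pointwise by $S_\alpha$ for $\alpha\notin\Lambda$. By Lemma 1.1(iv) and (1.1), it vanishes on $H$. So $S'$ is irreducible.

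Suppose $S'$ contains transvections. They generate a normal subgroup, for which $\Gamma$ is semisimple. Each transvection moves just one summand, so the summands are nonisomorphic and have dimension at least 2. The elements of $S_\alpha$ fix hyperplanes and cannot permute such summands. Hence there is only one summand, and (Q4) applies. In the symplectic case with $r>2$, the group $S_\alpha$ consists of similitudes, and so fixes $\alpha^\perp$. Then (A) follows from Lemma 1.1(iv).

Now suppose there are no transvections. Root vectors are $p$-nilpotent by Lemma 1.1(i). Each nontrivial $S_\alpha$ is generated by a reflection $s_\alpha\gamma=\gamma-\gamma(\alpha^\vee)\alpha$. Call two such roots adjacent if $\beta(\alpha^\vee)\ne0$. This relation is symmetric, since otherwise $(s_\alpha s_\beta)^2$ would be a transvection. Label the edge by $\alpha(\beta^\vee)\beta(\alpha^\vee)=\pm1$.

We claim that the product of the labels on every cycle is 1. For a triangle put $\beta'=s_\alpha\beta$. The numbers
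$$\beta'(\gamma^\vee)=\beta(\gamma^\vee)-\beta(\alpha^\vee)\alpha(\gamma^\vee),\qquad \gamma(\beta'^\vee)=\gamma(\beta^\vee)-\alpha(\beta^\vee)\gamma(\alpha^\vee)$$
vanish simultaneously, which gives the claim. In a longer chordless cycle, replacing two consecutive vertices $\alpha,\beta$ by $s_\alpha\beta$ shortens the cycle and preserves the product.

So there are signs $l_\alpha$ with $l_\alpha\beta(\alpha^\vee)=l_\beta\alpha(\beta^\vee)$, and $(\alpha,\gamma)=l_\alpha\gamma(\alpha^\vee)$ defines the form. The remaining assertions follow from irreducibility and Lemma 1.1(iv). ∎

## 2. Invariant Forms and the Classical Case

### 2.1. Invariant forms

**Lemma 2.1.** *Let $b$ be a nonzero $H$-invariant symmetric form on $\bigoplus_{\alpha\ne0}L_\alpha$. Suppose $b([x,y],z)=b(x,[y,z])$ for all root vectors with pairwise independent weights summing to zero. Then $b$ extends to a nondegenerate invariant symmetric form on $L$.*

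**Proof.** Let $x,x'$ be root vectors with weights in $\langle\alpha\rangle$, and $y,y'$ root vectors with weights outside $\langle\alpha\rangle$, the total weight being zero. Then
$$b([[x,x'],y],y')=b([x,y],[x',y'])-b([x',y],[x,y'])=b([[y,y'],x],x').$$
Together with (1.1), this gives invariance on $L_\alpha\times L_\alpha\times L_\alpha$.

Next suppose that $[x,x']$ and $[y,y']$ lie in $H$. The outer terms are then equal even when $y\in L_{\pm\alpha}$. Indeed, by (1.1) we may take $y=[y_1,y_2]$ with weights outside $\langle\alpha\rangle$, and apply the previous case to the two terms of $[y,y']=[y_1,[y_2,y']]-[y_2,[y_1,y']]$.

Hence $b(h,[x,x']):=b([h,x],x')$ is well defined and symmetric on $H$. The extended form is invariant under the root vectors, which generate $L$. It is nondegenerate by simplicity. ∎

Given such a form, let $C$ be the Casimir element of $b|_H$ in $U(H)$, and let $\lambda(\gamma)=\lambda(-\gamma)$ be its eigenvalue on $V_\gamma$.

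**Lemma 2.2.** *If $\alpha$ is a root with $\lambda(\alpha)\ne0$, then $\dim L_\alpha$ is 1 or 3. In the second case $L^\alpha$ is a perfect central extension of $\mathfrak{psl}_3$, with center in $H_\alpha$.*

**Proof.** Let $\Omega=\sum h_i\otimes h^i$ for dual bases of $H$. Its only eigenvalue on $L_\alpha\otimes L_\alpha$ is $(\lambda(2\alpha)-2\lambda(\alpha))/2=\lambda(\alpha)$. For $x,x'\in L_\alpha$ and $w,w'\in L_{-\alpha}$,
$$\pm b([x,x'],[w,w'])=(b\otimes b)\big(\Omega(x\otimes x'-x'\otimes x),\,w\otimes w'\big).$$
So the bracket $\wedge^2L_\alpha\to L_{-\alpha}$ is injective, and $\dim L_\alpha\le3$. Dimension 2 is impossible, because $b([x,x'],x'')$ is alternating.

In dimension 3 both brackets $\wedge^2L_{\pm\alpha}\to L_{\mp\alpha}$ are bijective. Then every nonzero root vector generates $L^\alpha$ as an ideal. So $N_\alpha$ has weight zero and is central. ∎

### 2.2. Alternative (A)

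**Theorem 2.3.** *If* (A) *holds and $\dim L>248$, then $L$ is $\mathfrak{psl}_n$, $\mathfrak{so}_n$ or $\mathfrak{sp}_{2n}$.*

**Proof.** (a) For independent $\alpha,\beta$, the ideal $H_\alpha\cap H_\beta$ is nil and contains $[H_\alpha,H_\beta]$. By (1.1), $\bar H$ is abelian, so $\bar H=T$. Define $b$ by $[x,w]=b(x,w)t_\alpha$ in $\bar H$, for $x\in L_\alpha$ and $w\in L_{-\alpha}$. The Jacobi identity gives the hypothesis of Lemma 2.1.

The extended form satisfies $b(t,t_\alpha)=\alpha(t)$, and the nil ideal of $H$ is orthogonal to $T$. Thus the form on $\Gamma$ is symmetric, and no $H_\alpha$ with $\alpha$ a root is nil. Hence $\lambda(\alpha)=(\alpha,\alpha)\ne0$ for all roots. By Lemma 2.2 and the dimension hypothesis, $r\ge3$.

(b) Suppose $\dim L_\alpha=3$, and let $\beta\notin\langle\alpha\rangle$ be a root with $(\alpha,\beta)\ne0$. The $L^\alpha$-composition factors of $L(\beta+\langle\alpha\rangle)$ are restricted $\mathfrak{psl}_3$-modules. The nontrivial irreducible ones are the adjoint and Steinberg modules, with multiplicities $(3,1,3)$ and $(9,9,9)$. So $\dim L_\beta=3$, and all four lines of $\langle\alpha,\beta\rangle$ consist of roots.

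This plane is therefore anisotropic, with two orthogonal lines of each norm. By connectedness all roots have multiplicity 3, so independent roots of equal norm are orthogonal. Every root outside $\langle\alpha,\beta\rangle$ is then orthogonal to that plane. This contradicts $r\ge3$.

Thus the root spaces are one-dimensional, $H=T$, and root vectors have cube zero. Choose $e_\alpha$ with $b(e_\alpha,e_{-\alpha})=1$.

(c) We show that $L$ is semisimple over $L^\alpha\cong\mathfrak{sl}_2$. The only case to consider is a reducible module $L(\beta+\langle\alpha\rangle)$ with three weights. Take $\beta\perp\alpha$. As above, $(\beta,\beta)=(\alpha,\alpha)$. Put $\gamma=-\alpha-\beta$ and $n_\pm=b([e_{\pm\alpha},e_{\pm\beta}],e_{\pm\gamma})$.

Since $L_\beta$ gives a trivial composition factor, $n_+n_-=0$. So $e_{-\gamma}e_\gamma$ kills $L_\alpha$, and the $L^\gamma$-module $L(\alpha+\langle\gamma\rangle)$ has no two-dimensional factor. It is then irreducible, with highest weight $\alpha$ and lowest weight $-\beta$. Hence $n_+=n_-=0$. The same holds with $-\alpha$ in place of $\alpha$, so $L_\beta$ splits off.

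(d) The action of $L^\alpha$ therefore integrates to $SL_2$, with highest weights at most 2. For irreducible restricted modules $M_1,M_2,M_3$, the space $\operatorname{Hom}_{\mathfrak{sl}_2}(M_1\otimes M_2,M_3)$ has dimension at most one, so $SL_2$ fixes it. Thus $SL_2$ acts by automorphisms.

These groups generate a connected group $G\subseteq\operatorname{Aut}L$ with $\operatorname{ad}L\subseteq\operatorname{Lie}G$. It is irreducible on $L$ and contains no nontrivial scalars, so it is semisimple. Since $\operatorname{ad}L$ is a simple ideal of $\operatorname{Lie}G$ with zero centralizer, $G$ is simple. As $\dim L>248$, it has type A, B, C or D. ∎

## 3. Ideals in Sections

*In Chapters 3, 4 and 6 we assume* (B). Every $\alpha\ne0$ is then a root. If some $\gamma\notin\langle\alpha\rangle$ vanished on $H_\alpha$, symmetry and (1.1) would make $H$ nil. By Lemma 1.1(iii) and symmetry, for independent $\alpha,\gamma$ we obtain
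$$\gamma(H_\alpha)\ne0,\qquad \gamma(x^3)\ne0\ \text{ for some }x\in L_\alpha,\qquad [L_\alpha,L_\gamma]=L_{\alpha+\gamma}. \tag{3.1}$$

### 3.1. A bound on ranks

**Lemma 3.1.** *The dimension of $V_\alpha$, and the codimension in $L_\gamma$ of $\{x\mid[x,L_{-\gamma}]\subseteq\ker V_\alpha\}$, are bounded by an absolute constant for all $\alpha,\gamma$.*

**Proof.** Let $\alpha,\gamma$ be independent. Let $D$ be the least dimension of a nonzero restricted $L(\gamma)$-module $M$ with weights in $\alpha+\langle\gamma\rangle$. By symmetry and duality, $D$ does not depend on the pair. Also $\dim V_\alpha\le D$. Put $\rho=2\log_3D+6$.

(a) By (Q5), a subalgebra of $N_\gamma$ of codimension at most $\log_3D$ has an eigenvector in $M$. So there are subspaces $Q_\pm\subseteq L_{\pm\gamma}$ of codimension at most $\rho/2$ such that $[Q_+,Q_-]$ kills a nonzero weight vector. Pass to an irreducible quotient of the $H$-module generated by that vector, and take a matrix coefficient. Using symmetry to adjust the weight, we obtain a functional $f$ on $H/\ker V_\alpha\subseteq\operatorname{End}V_\alpha$ with the following properties:

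$(*)$ $f(1)=1$, and $f([\,,])$ has rank at most $\rho$ on $L_\gamma\times L_{-\gamma}$.

(b) If $\alpha$ is not solvable, the quotient of $L(\alpha)$ by its nilradical acts faithfully on its unique minimal ideal $\mathfrak s\otimes O_j$, the image of $L^\alpha$. The zero weight space of this ideal is $O_jt$, and its $\alpha$-space contains $V_\alpha$. Thus $H_\alpha$ acts on $V_\alpha$ as the associative algebra $O_j$. By (Q3), $V_\alpha$ is $O_j$-free, so $3^j\le\dim V_\alpha$.

(c) If $\dim V_\alpha=1$, put $\mu=\alpha$. By (b), the $L(\alpha)$-submodule $W$ of $L^*$ generated by $\mu$ has bounded dimension. Here functionals on $H$ are extended by zero.

If $\dim V_\alpha>1$, take a noncentral $a$ in the second center of $H/\ker V_\alpha$, and put $\mu(h)=[a,h]\in F$. Then $\mu$ kills $[H,H]$. It also kills $H_\alpha$. This is clear for solvable $\alpha$. Otherwise, for $z$ in the image of $H_\alpha$, part (b) shows that $[a,z^2]=2\mu(z)z$ is a scalar, which forces $\mu(z)=0$. So $W=F\mu$ in this case. Moreover $\mu=f([a,\cdot\,])$ for every $f$ as in $(*)$.

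(d) Acting on a bilinear form by a Lie algebra element at most doubles its rank. So in both cases the pairing $L(\gamma+\langle\alpha\rangle)\times L(-\gamma+\langle\alpha\rangle)\to W^*$ has left kernel of codimension at most $c\rho$, with $c$ absolute. This kernel is an $L(\alpha)$-submodule, and by (1.1) it is proper for some $\gamma\notin\langle\alpha\rangle$. Hence
$$D\le c\,(2\log_3D+6),$$
and $D$ is bounded.

Every nonzero ideal of $H/\ker V_\alpha$ contains 1, so $f$ generates the dual $H$-module. With $(*)$, this proves the lemma for independent $\alpha,\gamma$. For $\gamma\in\langle\alpha\rangle$ it follows from (b). ∎

### 3.2. Triangulable ideals

Let $\sigma(x)$ denote the semisimple part of $x$.

**Proposition 3.2.** *The dimension of $L$ is bounded in terms of $r$. Each nonzero subspace $\Lambda$ determines an ideal $A(\Lambda)$ of $L(\Lambda)$, of codimension bounded in terms of $\dim\Lambda$, such that:*

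(i) *$[A(\Lambda),A(\Lambda)]$ is nil, and $\sigma:A(\Lambda)\to T_\Lambda$ is linear;*

(ii) *$A(\Lambda)\cap L(\Lambda')\subseteq A(\Lambda')$ for $0\ne\Lambda'\subseteq\Lambda$;*

(iii) *the family $A(\Lambda)$ is preserved by symmetry.*

**Proof.** Here "bounded" means bounded in terms of $\dim\Lambda$. A restricted subalgebra of codimension $c$ contains a restricted ideal of codimension at most $9^c$, namely the kernel of the module induced from the trivial one.

Let $\dim\Lambda\ge2$. The common stabilizer in $L(\Lambda)$ of the functionals on the algebras $H/\ker V_\alpha$, $\alpha\in\Lambda$, has bounded codimension by Lemma 3.1. So it contains a restricted ideal $I(\Lambda)\supseteq T_\Lambda$ of bounded codimension. By (3.1), $I(\Lambda)$ contains no root space. Hence $\Lambda$ vanishes on $I(\Lambda)\cap H$, and $I(\Lambda)$ is nilpotent with maximal torus $T_\Lambda$. Taking $\Lambda=\Gamma$ gives the first assertion.

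For $\gamma\notin\Lambda$, the image of $L(\gamma+\Lambda)$ modulo $I(\Lambda+\langle\gamma\rangle)$ is a nonzero module of bounded dimension. By (Q5), all irreducible restricted $I(\Lambda)$-modules have bounded dimension. Let $V$ be one of largest dimension $\delta$, and suppose $\delta>1$. If an irreducible module $V'$ of dimension $\delta$ stayed irreducible over $\ker V$, then $V'\otimes V$ would be irreducible. So the irreducible modules of $\ker V$ have dimension less than $\delta$.

Iterating, we reach a restricted subalgebra of bounded codimension with nil commutator algebra. Let $\mathfrak q$ be the quotient of $L(\Lambda)$ by its largest nil ideal. We have shown that $\mathfrak q$ has an abelian ideal of bounded codimension. By intersection, the same is true when $\dim\Lambda=1$.

The ideals $J$ of $\mathfrak q$ maximizing $\dim J+\dim C_{\mathfrak q}(J)$ are closed under intersections and centralizers. The least of them is therefore abelian, restricted, canonical and of bounded codimension. Let $A'(\Lambda)$ be its preimage. By (3.1), $A'(\Lambda)\cap T=T_\Lambda$, so (i) holds for $A'(\Lambda)$.

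Finally, let $A(\Lambda)$ be the largest ideal of $L(\Lambda)$ whose intersection with $L(\Lambda')$ lies in $A'(\Lambda')$ for all $0\ne\Lambda'\subseteq\Lambda$. These are boundedly many linear conditions on the abelian ideal, on which $\mathfrak q$ acts through a restricted algebra of bounded dimension. So the codimension remains bounded. ∎

### 3.3. Two gluing statements and the invariant $d$

**Lemma 3.3.** (i) *Let $r\ge5$. Suppose given spaces $D_\alpha$ $(\alpha\ne0)$ and isomorphisms $\iota_{\beta\alpha}:D_\alpha\to D_\beta$ for independent pairs, with $\iota_{\gamma\beta}\iota_{\beta\alpha}=\iota_{\gamma\alpha}$ for independent triples. Then there are isomorphisms $j_\alpha:D\to D_\alpha$ from a single space $D$, with $j_\beta=\iota_{\beta\alpha}j_\alpha$.*

(ii) *Let $\Lambda_0$ have codimension at least 5 in $\Lambda$. Suppose $f:\Lambda\setminus\Lambda_0\to F$ satisfies*
$$f(\gamma)-f(\gamma+\nu)-f(\gamma+\nu')+f(\gamma+\nu+\nu')=0$$
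*whenever $\gamma\notin\Lambda_0+\langle\nu,\nu'\rangle$. Then $f$ is affine.*

**Proof.** (i) Fix $\alpha_0$, and put $j_\beta=\iota_{\beta\gamma}\iota_{\gamma\alpha_0}$ with $\gamma\notin\langle\alpha_0,\beta\rangle$. Any two choices of $\gamma$ agree with a third in general position.

(ii) The difference $f(\gamma+\nu)-f(\gamma)$ is the same at any two points independent modulo $\Lambda_0+\langle\nu\rangle$. So it depends only on $\nu$, and it is additive in $\nu$. Subtracting this additive function from $f$ leaves a constant. ∎

Let $U_\alpha$ be the image of $H_\alpha$ in $\bar H$. By symmetry,
$$d=\dim U_\alpha$$
does not depend on $\alpha\neq0$.

## 4. The Case That $d$ Is Small

**Theorem 4.1.** *The rank $r$, and hence $\dim L$, is bounded in terms of $d$.*

In this chapter "bounded" means bounded in terms of $d$. We suppose that $r$ is large and derive a contradiction.

### 4.1. Construction of an invariant form

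For $\alpha\notin\Lambda$, the dimension of $U_\alpha\cap\sum_{\beta\in\Lambda\setminus0}U_\beta$ is a nondecreasing function of $\dim\Lambda$, by symmetry. Choose a bounded $k\ge2$ such that its values at $k$ and $2k$ agree. For $\dim\Lambda=k$ the intersection $U_\alpha^0$ does not depend on $\Lambda$, as one sees by comparing two choices with a third in general position.

The ideal $U^0=\sum_\alpha U_\alpha^0$ lies in $\sum_{\beta\in\Lambda\setminus0}U_\beta$ for every $k$-dimensional $\Lambda$, so it has bounded dimension. The images $D_\alpha$ of $U_\alpha$ in $\bar H/U^0$ are nonzero, since $\dim\bar H\ge r$. By the choice of $k$, the sum $D_\alpha+D_\beta+D_\gamma$ is direct for independent $\alpha,\beta,\gamma$. In particular $[\bar H,\bar H]\subseteq U^0$, by (1.1).

By (3.1) and the Jacobi identity, $D_{\alpha+\beta}\subseteq D_\alpha\oplus D_\beta$. It is the graph of an isomorphism $\iota_{\beta\alpha}$. An element $(v,v',v'')$ of $D_{\alpha+\beta+\gamma}$ satisfies $v'=\iota_{\beta\alpha}v$ and $v''=\iota_{\gamma\beta}v'=\iota_{\gamma\alpha}v$. So Lemma 3.3(i) gives maps $j_\alpha:D\to D_\alpha$. The same description shows that $j_{\alpha+\beta}=j_\alpha+j_\beta$, and hence $j_{-\alpha}=-j_\alpha$.

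For each nonzero $\ell\in D^*$, the form $\ell(j_\alpha^{-1}[x,w])$ on $L_\alpha\times L_{-\alpha}$ satisfies Lemma 2.1. Invariant forms on $L$ are proportional, so $\dim D=1$. We get an invariant form $b$ and a linear map $j:T^*\to\bar H/U^0$ with
$$h\equiv j\big(b(h,\cdot)|_T\big)\pmod{U^0}\qquad(h\in H).$$
Thus $H\cap T^\perp$ maps into $U^0$, and the radical of $b|_T$ has bounded dimension. Let $T'$ be a vector space complement to this radical in $T$. Then $H=T'\oplus H'$ orthogonally, where $H'$ is an ideal whose image $\bar H'$ has bounded dimension.

**Lemma 4.2.** *We have $\lambda(\alpha)\ne0$ for all $\alpha\neq 0$.*

**Proof.** Otherwise $\lambda=0$ on $\Gamma$, by symmetry. Write $\lambda=Q+\lambda'$. Here $Q$ is a quadratic form of rank $\dim T'$, and $\lambda'(\gamma)$ is the eigenvalue on $V_\gamma$ of a central element $C'\in U(\bar H')$ of degree at most 2.

Take a basis $x_i$ of $\bar H'$ adapted to a flag of ideals, and a bounded power $q_0$ of 3 such that the $x_i^{q_0}$ are central. Then $U(\bar H')$ is free over $F[x_i^{q_0}]$, and its rank $q$ is a bounded power of 3. Each fibre has a single irreducible module, by Engel's argument applied along the flag to $\operatorname{Hom}(V,V')$. So $\lambda'(\gamma)^q$ is the value of the norm of $C'$. It is thus a polynomial of bounded degree in boundedly many linear functions $\gamma\mapsto\gamma(z_i)$, with $z_i\in T$.

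Functions on $\Gamma$ form the restricted enveloping algebra $u(T)$. Reducing cubes, we can express $\lambda'^q$ by reduced PBW monomials in a subspace of $T$ of bounded dimension. But $-\lambda'^q=Q^q$ is a quadratic form of rank $\dim T'$. This contradicts the PBW theorem. ∎

By Lemma 2.2 and symmetry, all root spaces have the same dimension, either 1 or 3.

### 4.2. Multiplicity three

Suppose the dimension is 3. We first show that $H=T$.

For independent $\alpha,\beta$, consider the nine-dimensional $(T+L^\alpha)$-module $L(\beta+\langle\alpha\rangle)$. By (3.1), its composition factors have dimensions divisible by 3. If it is reducible, then $L^\alpha$ maps onto $\mathfrak{sl}_3$, and $L_\alpha$ maps onto the span of $E_{12},E_{23},E_{31}$.

In that case represent the $(1,1)$ entry on $H_\alpha$ as $b(z,\cdot)$, with $z\in H$. On $L^\alpha$ the form $b$ is a nonzero multiple of the trace form. So $z$ acts on $L_\alpha$ as a nonzero multiple of $\operatorname{ad}E_{11}$. This is impossible, because $z$ has only one eigenvalue there.

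The modules are therefore irreducible. By Schur's lemma, the centralizer $J=H\cap H_\alpha^\perp$ of $L^\alpha$ in $H$ acts diagonally on all root spaces. Hence $J\subseteq T_\alpha$, and so $H\cap T^\perp\subseteq H_\alpha$. An element of $H_\alpha\cap T^\perp$ has zero image in $\mathfrak{psl}_3$, so it lies in $J$. Thus $H\cap T^\perp\subseteq\bigcap_\alpha T_\alpha=0$, and $H=T$.

Now $\lambda(\gamma)=(\gamma,\gamma)$ for the dual form on $T^*$. Take $x\in L_\alpha$ and $\gamma$ with $\gamma(x^3)\ne0$, and $t\in T$ orthogonal to $T_\alpha$ with $\alpha(t)=1$. The tori $T_\alpha\oplus F(t+sx)$ all have the same Gram matrix. As $s$ varies, their weights extending $\gamma|_{T_\alpha}$ take all values on $t+sx$. So one of these tori has an isotropic root $\delta$. We pass to that torus. The multiplicities do not change.

Let $t_\delta$ be dual to $\delta$. The formula in Lemma 2.2 gives $b([L_\delta,L_\delta],[L_{-\delta},L_{-\delta}])=0$. Each bracket $\wedge^2L_{\pm\delta}\to L_{\mp\delta}$ is zero or bijective, so we may assume that $L_{-\delta}$ is abelian.

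Choose $\beta$ with $\beta(t_\delta)\ne0$. On $L(\beta+\langle\delta\rangle)$, dual bases $x_i\in L_\delta$ and $w_i\in L_{-\delta}$ satisfy $[x_i,w_j]=\delta_{ij}\beta(t_\delta)$. For a common eigenvector $v$ of the $w_j$, the 27 vectors $x_1^ax_2^bx_3^cv$ $(0\le a,b,c\le2)$ are independent. The module has dimension 9, a contradiction.

### 4.3. Multiplicity one

Here $H=T$, and $Q(\gamma)=(\gamma,\gamma)$ has rank $r$ and does not vanish on $\Gamma\setminus0$. Normalize $b(e_\alpha,e_{-\alpha})=1$, and put $t_\alpha=[e_\alpha,e_{-\alpha}]$. For $\gamma\notin\langle\alpha\rangle$, let $\kappa(\alpha,\gamma)$ be the eigenvalue of $\kappa_\alpha=e_\alpha e_{-\alpha}+e_{-\alpha}e_\alpha$ on $L_\gamma$. Invariance gives $\kappa(\alpha,\gamma)=\kappa(\gamma,\alpha)$.

The Casimir element of $L(\alpha)$ acts on $L_\gamma$ by $C_\alpha(\gamma)=\kappa(\alpha,\gamma)+Q(\gamma)$. By (3.1), this depends only on $\gamma$ modulo $\alpha$. So the symmetric function
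$$f(\alpha,\gamma)=C_\alpha(\gamma)+Q(\alpha)$$
depends only on the plane $\langle\alpha,\gamma\rangle$.

Let $\Pi$ be a plane and $\gamma\notin\Pi$. For $\alpha\in\Pi\setminus0$, let $y_\alpha:\Pi\to\mathbb F_3$ be linear with kernel $\langle\alpha\rangle$. On $\gamma+\Pi$, the function $C_\alpha$ is a polynomial in $y_\alpha$ with quadratic term $-Ry_\alpha^2$, where $R$ is the sum of its three values. The sum of the $C_\alpha$ over the four lines of $\Pi$ is the Casimir element of $L(\Pi)$, so it is constant on $\gamma+\Pi$. The only linear relation among the four $y_\alpha^2$ is that their sum is zero. Hence $R=R(\Pi,\gamma)$ is the same for all four lines.

**Lemma 4.3.** *$R(\Pi,\gamma)$ does not depend on $\gamma$.*

**Proof.** Let $\mathfrak m$ be the span of the $e_\alpha$ and $t_\alpha$ for $\alpha\in\Pi\setminus0$. We claim that the trace on $L(\gamma+\Pi)$ of each weight zero element of degree at most 4 in $U(\mathfrak m)$ has the form $c+c'R$, with $c,c'$ independent of $\gamma$.

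The sum over $\mathbb F_3^2$ of a polynomial of degree at most 4 is its coefficient of $y_1^2y_2^2$. This proves the claim for PBW monomials with at most two root vectors. The other monomials reduce to these modulo commutators, without increase in degree. For three root vectors use $[e_\delta,e_\alpha e_\beta p]$, with $p$ of degree at most 2 in $\mathfrak m\cap T$. For four use $[e_\eta,e_\alpha e_\beta e_\delta t_\eta]$.

On the other hand, let $\alpha,\beta$ be a basis of $\Pi$. The trace of $\kappa_\alpha\kappa_\beta$ is
$$\sum_\Pi(Ry_\alpha^2+Q)(Ry_\beta^2+Q),$$
a monic quadratic polynomial in $R$. So $R$ takes at most two values. By symmetry, $SL(\Gamma/\Pi)$ permutes the level sets. This group is transitive on nonzero vectors and has no subgroup of index 2. ∎

In the space $\Pi+\langle\gamma\rangle$, the sum of $f$ over the four planes through any $\alpha\in\Pi\setminus0$ equals $f(\Pi)+R(\Pi,\gamma)$. By the lemma, all such sums, in all three-dimensional subspaces, equal one constant $\Phi$.

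Put $q_\alpha(\gamma)=f(\alpha,\gamma)-\Phi$, extended by zero on $\langle\alpha\rangle$. This is an even function on $\Gamma/\langle\alpha\rangle$ with zero sum over the four lines of each plane. That condition is the parallelogram law, so $q_\alpha$ is a quadratic form.

Let $e,h,e'$ be a standard basis of $L^\alpha\cong\mathfrak{sl}_2$, and put $a=Q(\alpha)$. The element $\Theta=(h+1)^2+4e'e$ acts on $L_\gamma$, $\gamma\notin\langle\alpha\rangle$, by a constant plus the quadratic form
$$q'=(q_\alpha-Q)/a+(\alpha,\cdot)^2/a^2.$$
It satisfies the usual relation $\Theta^3-2\Theta^2+\Theta=(h^3-h)^2+4e^3e'^3$. So, away from $\langle\alpha\rangle$, $\Theta^2$ is a polynomial function of degree at most 2.

Summing $\Theta^2$ over a coset of a plane shows that $q'$ has zero discriminant on that plane. The discriminant is a biquadratic polynomial in two spanning vectors, so it vanishes identically. Thus $q'$ has rank at most 1, and $q_\alpha-Q$ has rank at most 2.

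Finally, the sum of the $q_\alpha$ over the four lines of $\Pi$ vanishes outside $\Pi$, and hence everywhere. So $Q=4Q$ has rank at most 8. This contradiction proves Theorem 4.1. ∎

## 5. A Recognition Theorem

The generic torus is not used in this chapter. Let $V$ have dimension $n\ge20$, with $3\nmid n$. Let $\varepsilon_i$ be the weights of the diagonal subalgebra of $\mathfrak{sl}(V)$ on $V$.

**Theorem 5.1.** *Let $L$ be restricted simple, with a proper subalgebra $L_{(0)}$. Assume that:*

(a) *$L_{(0)}$ contains an $(n-1)$-dimensional torus $\mathfrak t$ and elements $e_{ij}$ which act on $L/L_{(0)}$ as the diagonal subalgebra and the matrix units of $\mathfrak{sl}(V)$ act on $V\oplus Z$ or on $V\oplus V^*\oplus Z$, with $Z$ trivial;*

(b) *there are $\mathfrak t$-weight vectors $y,w_1,w_2$ of weights $\varepsilon_3-\varepsilon_1-\varepsilon_2,\ \varepsilon_1,\ \varepsilon_2$, with $[w_1,[w_2,y]]\notin L_{(0)}$.*

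*Then $L$ is one of the algebras in part* (2) *of the Main Theorem.*

Enlarge $L_{(0)}$ to a maximal subalgebra. It is self-normalizing, hence restricted. The nonzero weight spaces generate $L$, so $V$ or $V^*$ survives in $L/L_{(0)}$.

Take a Weisfeiler filtration $L_{(i)}$, with graded algebra $G$. Thus $G_0$ acts faithfully and irreducibly on $U=G_{-1}$, and $U$ generates the negative part. So $U$ contains $V$ or $V^*$.

### 5.1. Determining the null component

**Lemma 5.2.** *Either $G_0\supseteq\mathfrak{sl}(U)$, or $\mathfrak{sp}(U)\subseteq G_0\subseteq\mathfrak{csp}(U)$.*

**Proof.** (a) We first find a decomposition $U=U_2\oplus U'$, with $\dim U_2=2$, such that $G_0\supseteq\mathfrak{sl}(U_2)$. This is clear unless $U=V\oplus V^*\oplus Z$. In that case $\mathfrak{gl}(U)$ is a semisimple $\mathfrak{sl}(V)$-module with two adjoint summands. If $G_0$ contains both, we are done. Assume it contains only $\mathfrak{sl}(V)$.

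By weights, $y$ lies in $L_{(0)}$ and acts as zero on $L/L_{(0)}$. Let $(\,,)$ be the natural symmetric form on $V\oplus V^*$, and put $\Psi(u,u',u'')=([u,[u',y]],u'')$. This is symmetric in $u,u'$. It is skew in $u,u''$ when $u'$ is $w_1$ or $w_2$. For nonzero $w$ of weight $-\varepsilon_3$ we get
$$\Psi(w_1,w,w_2)=-\Psi(w_1,w_2,w)=\Psi(w_2,w,w_1)\ne0.$$
So $[w,y]$ acts as a nonzero symmetric map $V\to V^*$, and $G_0\supseteq S^2V^*$.

The $V$-isotypic part of $G_0$ is $V\otimes B$, with $B\subseteq Z\oplus Z^*$. Suppose $G_0\cap\operatorname{Hom}(V^*,V)=0$. Bracketing then gives $f(z')=0$ for all $(z,f),(z',f')\in B$, and $V^*+(V\otimes B)V^*$ is a proper submodule of $U$. So $G_0$ contains $S^2V$ or $\wedge^2V$. The latter would give a second adjoint summand on bracketing with $S^2V^*$. Hence $G_0\supseteq S^2V+S^2V^*$, which provides $\mathfrak{sl}(U_2)$.

(b) Write $G_0=\mathfrak{sl}(U_2)\oplus(U_2\otimes B)\oplus\mathfrak c$, where now $B\subseteq U'\oplus U'^*$ and $\mathfrak c$ is the centralizer of $\mathfrak{sl}(U_2)$. By irreducibility, $B$ projects onto $U'$ and onto $U'^*$. For $(u,f),(u',f')\in B$, bracketing gives an element of $\mathfrak c$ which acts on $U'$ by $Y=u\otimes f'+u'\otimes f$, and on $U_2$ by the scalar $s=-(f(u')+f'(u))/2$.

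If $B\cap U'\ne0$, its stability under all these $Y$ forces $B\supseteq U'$. Then $B=U'\oplus U'^*$ and $G_0\supseteq\mathfrak{sl}(U)$. The same holds if $B\cap U'^*\neq0$.

Otherwise $B$ is the graph of a nondegenerate form on $U'$, invariant under every $Y-s$. As $Y$ has rank at most 2, we get $s=0$. So the form is alternating, and $\mathfrak{sp}(U)\subseteq G_0\subseteq\mathfrak{csp}(U)$. ∎

The module $G_{-2}$ is a quotient of $\wedge^2U$ without the weights $\pm(\varepsilon_1+\varepsilon_2)$. It is zero in the linear case. In the symplectic case the kernel is stable under symplectic transvections, so it contains all isotropic bivectors, and $\dim G_{-2}\le1$. Then $G_{-3}=0$, since the weights $\pm\varepsilon_i$ already occur in $U$.

### 5.2. Embedding into an algebra of Cartan type

Let $m=\dim L/L_{(0)}$. The algebra coinduced from the trivial $L_{(0)}$-module is $O=O_m$, and $L$ is a transitive restricted subalgebra of $\operatorname{Der}O=W(m;\underline1)$. An $O$-module with a compatible restricted action of $L$ is coinduced from its fibre at the origin. So its $L$-invariants correspond to the $L_{(0)}$-invariants of the fibre.

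**Lemma 5.3.** *Either $G_0\supseteq\mathfrak{sl}(U)$ and $G_1$ contains a field of nonzero divergence, or in suitable coordinates $L$ lies in $S(m;\underline1)^{(1)}$, $H(m;\underline1)^{(2)}$ or $K(m;\underline1)^{(1)}$. These three inclusions correspond to the linear case and to the symplectic cases of depth one and two.*

**Proof.** Suppose the depth is one and the first alternative fails. Then $L$ preserves $O\omega$, where $\omega$ is a volume form or a nondegenerate 2-form. Write $D\omega=f_D\omega$ for $D\in L$.

Assume $G_0$ is $\mathfrak{gl}(U)$ or $\mathfrak{csp}(U)$. We claim there is a 1-form $\theta$ with $D\theta=df_D$ for all $D\in L$. In the linear case, $L_{(1)}$ acts trivially on the 1-jets of $O\omega$ at the origin, and the identity of $G_0$ splits this jet module. This gives an invariant connection $\omega\mapsto\theta\otimes\omega$. In the symplectic case, $\wedge^3U$ has no zero weight for $\mathfrak{sp}(U)$. So $d\omega=\theta\wedge\omega$ for a unique $\theta$, and this $\theta$ serves.

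The invariant form $d\theta$ vanishes, because $G_0$ contains the identity. Hence $D\mapsto f_D-\theta(D)$ has constant values and is a character of $L$. It is nonzero on $L_{(0)}$, which is impossible.

Thus $G_0$ is $\mathfrak{sl}(U)$ or $\mathfrak{sp}(U)$, and we may take $\omega$ invariant. It is closed, by the same weight argument in the symplectic case. Since $L$ is perfect, $i_D\omega$ is exact for all $D\in L$. For a closed form killed by $D$, the Cartier operator satisfies
$$\mathcal C(i_{D^3}\omega)=i_D\,\mathcal C(\omega),$$
with the usual Frobenius twist [BK, Sec. 2.1]. As $L$ is restricted and transitive, $\mathcal C(\omega)=0$. So $\omega$ is exact.

Let $\omega_0$ be the constant term of $\omega$. The next homogeneous term is exact, so it is the Lie derivative of $\omega_0$ along a field $Y$ of positive degree. The substitution $x_i\mapsto x_i-Y(x_i)$ removes it. By induction we reach $\omega=\omega_0$.

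In depth two, $L$ preserves $O\theta$ for a contact form $\theta$. Choose coordinates in which its lowest term for the contact grading is the standard form $\theta_0$. The next term is $i_Yd\theta_0+f\theta_0$, with $\theta_0(Y)=0$. It is removed by a substitution as above and multiplication by $1-f$. So we may take $\theta=\theta_0$.

In each case $L$ is perfect, so it lies in the stated derived algebra. ∎

### 5.3. Determining the positive part

It remains to show that $G$ is all of $W(m;\underline1)$ in the first alternative of Lemma 5.3, and all of the ambient algebra in the others. We use the standard bases of [SF, Chap. 4]. Each of these simple algebras is generated, under its negative part, by its top component, which is irreducible over the null component.

*The linear case.* The weight $\varepsilon_3-\varepsilon_1-\varepsilon_2$ occurs in $G$. So some weight vector for $\mathfrak{sl}(U)$ involves a monomial $x^a\partial_i$ with two variables $x_j,x_k$ other than $x_i$. Differentiating gives $x_jx_k\partial_i\in G$. Applying $\mathfrak{sl}(U)$, we obtain all quadratic $f\partial_i$ with $\partial_if=0$.

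Let $f$ be a monomial of degree at least 3, free of $x_1$, in which some other variable, say $x_2$, has exponent $a\le1$. Write $f=gg'$, with $g$ quadratic and free of $x_2$. Then $[g\partial_2,x_2g'\partial_1]=(a+1)f\partial_1$. So $f\partial_1\in G$ by induction, and likewise for the other indices.

Every monomial is a product $fg$, with $f$ free of $x_1,x_3$ and $g$ free of $x_2,x_4$. Since
$$[f\partial_1,g\partial_2]=\partial_1(fg)\partial_2-\partial_2(fg)\partial_1,$$
we get $G\supseteq S(m;\underline1)^{(1)}$.

In the first alternative, some $E\in G_1$ has divergence $x_1$, and $\operatorname{div}[D,E]=D(x_1)$ for divergence-free $D$. A suitable $D$ of top degree in $S(m;\underline1)^{(1)}$ then shows that $G$ meets the top component of $W(m;\underline1)$. So $G=W(m;\underline1)$.

*The symplectic cases.* We use generating functions in $x_i,y_i$ $(1\le i\le l)$, and also $z$ in depth two. Differentiating a weight vector as above gives a product of three variables from distinct pairs. Brackets with quadratics give all such products, then $x_1^2x_3$ and $(x_1y_1\pm x_2y_2)x_3$, and then $x_1^2y_1$. So $G$ contains all cubics in the $x_i,y_i$.

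Let $f$ be a monomial in these variables with $4\le\deg f<4l$. Suppose some pair, say $x_1,y_1$, is absent. Write $f=gg'$ with both degrees at least 2. Then
$$2f=\{x_1g,y_1g'\}-\{y_1g,x_1g'\}.$$
Otherwise, after renaming, $f=x_1^ay_1^bgg'$ with $a\le1$, where $g,g'$ have degree at least 2 and involve disjoint sets of the other pairs. Then $(a+1)f=\{x_1^{a+1}y_1^bg,\,y_1g'\}$. By induction $f\in G$. This settles depth one.

In depth two, suppose $[G_1,G_{-2}]=0$. Then $L_{(0)}$ acts on $L/L_{(0)}$ through $G_0$. The zero weight line for $\mathfrak{sp}(U)$ is killed by the short root vectors, which generate $\mathfrak{sp}(U)$. So this line is $L_{(0)}$-stable, and its preimage is a subalgebra, contrary to maximality.

Hence $G$ contains all $zx_i$ and $zy_i$. Bracketing these with the monomials above gives all $zg$ with $\deg g\le4l-3$. Bracketing again gives all $z^2g$ with $\deg g\le4l-5$. Finally,
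$$[z^2g,zg']=-(2+\deg gg')\,z^2gg'.$$
If $3\nmid 4l+2$, this yields the monomial with $\deg gg'=4l$. Otherwise it yields all those with $\deg gg'=4l-1$. In either case we have the top component of $K(2l+1;\underline1)^{(1)}$. This proves Theorem 5.1. ∎

## 6. The Case That $d$ Is Large

**Theorem 6.1.** *If* (B) *holds and $d$ is sufficiently large, then $L$ satisfies the hypotheses of Theorem 5.1.*

Below we choose integers $k_1,k_2,n$, all bounded by absolute constants. Call a subspace of $\Gamma$ *small* if its dimension is at most $n+10$. We take $d$ large compared with these bounds. Then $r$ is large too, by Proposition 3.2.

### 6.1. Semisimple parts of root vectors

**Lemma 6.2.** *Let $\Lambda$ be small, $\alpha\in\Lambda\setminus0$ and $\gamma\notin\Lambda$. There is $a\in A(\Lambda)_\alpha$ with $\gamma(\sigma a)\ne0$.*

**Proof.** Otherwise $A(\Lambda)_{\pm\alpha}$ is nil, by symmetry. The existence of nil subspaces of a given codimension in $L_{\pm\alpha}$ is a closed condition, so it holds for the tori (1.2). Put $A=A(\langle\alpha\rangle)$. Then each $\sigma([t(s),A])$ has bounded dimension.

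Modulo $A$, the spaces $L_{\pm\alpha}$ lie in the span of boundedly many elements $t(s)$. So $\sigma(J)$ has bounded dimension, where
$$J=[A_\alpha,L_{-\alpha}]+[L_\alpha,A_{-\alpha}].$$
Now $J$ has bounded codimension in $H_\alpha$, and $H$ acts on $A/[A,A]$ through a restricted algebra of bounded dimension. Hence $J\cap\ker\sigma$ contains an ideal of $H$ of bounded codimension in $H_\alpha$. This ideal is nil, so $d$ is bounded, a contradiction. ∎

Such an element $a$ is injective on the $\gamma$-weight space of any restricted $L$-module.

### 6.2. A distinguished linear form

For $x\in L_\alpha$, let $\operatorname{rk}x$ be the dimension of the image of $[x,L_{-\alpha}]$ in $\bar H$. Let $c\geq1$ bound the codimension of $A(\langle\alpha\rangle)$ in $L(\alpha)$. Then $\operatorname{rk}\le c$ on $A(\langle\alpha\rangle)_\alpha$. For nonzero weights, the Jacobi identity gives
$$\operatorname{rk}[x,x']\le\operatorname{rk}x+\operatorname{rk}x',\qquad \operatorname{rk}[h,x]\le2\operatorname{rk}x\quad(h\in H).$$
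Choose a bounded $j\ge c$ such that the elements of rank at most $j$, and those of rank at most $2j$, span the same subspace $K_\alpha$ of $L_\alpha$. If $K_\alpha=L_\alpha$, then $d\le2cj$. So $K_\alpha$ is proper.

Let $E_\beta\subseteq L^*_\beta=(L_{-\beta})^*$ be the annihilator of $K_{-\beta}$. Then $1\le\dim E_\beta\le c$, and $A(\Lambda)_\alpha E_\beta\subseteq E_{\alpha+\beta}$ for $\beta\notin\Lambda$.

**Lemma 6.3.** *There are a bounded $k_2\geq3$ and nonzero vectors $v_\beta\in E_\beta$ $(\beta\ne0)$ such that, for all small $\Lambda$ with $\dim\Lambda\ge k_2$,*
$$a\,v_\beta=\beta(\sigma a)\,v_{\alpha+\beta}\qquad(a\in A(\Lambda)_\alpha,\ \beta\notin\Lambda). \tag{6.1}$$
*If $\alpha\neq0$, this holds for all $\beta\in\Gamma$, with $v_0=0$.*

**Proof.** (a) Let $\Lambda'\subseteq\Lambda$ and $\gamma\notin\Lambda$. The algebra $A(\Lambda)\cap L(\Lambda')$ acts triangularly on $\bigoplus_{\beta\in\gamma+\Lambda'}E_\beta$, with the single eigenvalue $\gamma\sigma$. An eigenvector $\xi$ satisfies $a\xi_\beta=\gamma(\sigma a)\xi_{\beta+\alpha}$. By Lemma 6.2, it is determined by any one component. Let $\Delta_\gamma(\Lambda',\Lambda)\ne0$ be the space of $\gamma$-components of eigenvectors.

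This space decreases with $\Lambda'$ and increases with $\Lambda$. Its dimension is a function $\delta(\dim\Lambda',\dim\Lambda)\le c$. By the pigeonhole principle, choose a bounded $k_2\ge2^{c+2}$ with $\delta(k,k_2)=\delta(k,2k_2)$ for all $k\le2^{c+2}$. Then choose $2\le k_1\le2^{c+1}$ with $\delta(k_1,2k_2)=\delta(2k_1,2k_2)$.

For pairs of dimensions $(k_1,k_2)$, the space $\Delta_\gamma$ does not depend on the pair. To see this, compare two pairs with a third in general position, through their sums. Likewise, the map $\Delta_\gamma\to\Delta_{\gamma+\alpha}$ given by $\xi_\gamma\mapsto\xi_{\gamma+\alpha}$ does not depend on the pair with $\alpha\in\Lambda'$. Indeed it equals $a/\gamma(\sigma a)$, and $a$ may be taken in the ideal attached to the sum.

Since $k_1\ge2$, these maps satisfy Lemma 3.3(i). The images $v_\beta$ of one nonzero vector satisfy (6.1) when $\dim\Lambda=k_2$. Larger $\Lambda$ are covered by Proposition 3.2(ii).

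(b) Let $x\in L_\alpha$, $\alpha\ne0$, and $u\in T_\alpha$. Suppose $xv_\beta=\beta(u)v_{\alpha+\beta}$ for all $\beta$ outside a subspace of bounded dimension. We extend this to any $\beta\notin\langle\alpha\rangle$.

Choose $\Lambda\ni\alpha$ of dimension $k_2$ and $\nu\in\Lambda$, both in general position. Choose $a\in A(\Lambda)_\nu$ with $\beta(\sigma a)\ne0$. Then $[a,x]\in A(\Lambda)$, and evaluation at general weights gives $\sigma[a,x]=-\nu(u)\sigma a$. Hence
$$a\,xv_\beta=x\,av_\beta+[a,x]v_\beta=\beta(\sigma a)\beta(u)v_{\alpha+\beta+\nu}.$$
Injectivity of $a$ gives the formula at $\beta$.

For $\beta=\alpha$, choose instead $\Lambda\not\ni\alpha$ and $a\in A(\Lambda)_\nu$ with $\alpha(\sigma a)\neq0$. The previous step applies to $[a,x]$, with $\alpha(\sigma a)u-\nu(u)\sigma a$ in place of $u$. The same computation gives $axv_\alpha=0$, so $xv_\alpha=0$.

Finally, for $x\in A(\Lambda)_\alpha$ we have $xv_{-\alpha}=0$, because $[x,H]\subseteq K_\alpha$. ∎

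For a function $f$ on $\Gamma$, put $\chi_f=\sum_\beta f(\beta)v_\beta$, and let $\chi=\chi_1$. We identify the affine functions with $F\oplus T$. By the lemma,
$$a\chi=\chi_{\sigma a}=(\sigma a)\chi\qquad(a\in A(\Lambda)_\alpha,\ \alpha\ne0). \tag{6.2}$$

**Lemma 6.4.** *Let $k_2\le\dim\Lambda\le n+8$ and $x\in L(\Lambda)$. If $(x\chi)_\gamma\in Fv_\gamma$ for one $\gamma\notin\Lambda$, then $x\chi$ agrees outside $\Lambda$ with $\chi_f$ for an affine function $f$.*

**Proof.** Put $\xi=x\chi$. Let $\Lambda'=\Lambda+\langle\nu,\nu'\rangle$ and $a\in A(\Lambda')_\nu$. Since $\sigma a$ commutes with $x$, we have $(a-\sigma a)\xi=[a,x]\chi$ outside $\Lambda'$. That is,
$$a\xi_\gamma-\gamma(\sigma a)\xi_{\gamma+\nu}=\gamma(\sigma[a,x])\,v_{\gamma+\nu}\qquad(\gamma\notin\Lambda').$$
By Lemma 6.2, the condition $\xi_\gamma\in Fv_\gamma$ spreads to all $\gamma\notin\Lambda$. Write $\xi_\gamma=f(\gamma)v_\gamma$. The same equation shows that $f(\gamma)-f(\gamma+\nu)$ is constant on $\gamma+\Lambda'$. Now apply Lemma 3.3(ii). ∎

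Let $Z'(\Lambda)$ be the space of these elements $x$, and let $Z(\Lambda)$ be the subspace on which $f=0$. Then $Z(\Lambda)$ is the stabilizer of the part of $\chi$ outside $\Lambda$, so it is a subalgebra. By Lemma 6.4,
$$Z(\Lambda')\cap L(\Lambda)=Z(\Lambda)\qquad(\Lambda\subseteq\Lambda'). \tag{6.3}$$

**Lemma 6.5.** *Let $k_2+5\le\dim\Lambda\le n+8$, and let $L'(\Lambda)$ be the common kernel in $L(\Lambda)$ of the $\chi_f$ with $f$ affine. The image of $L'(\Lambda)$ in $L(\Lambda)/Z'(\Lambda)$ has dimension at most a constant $c_1$ independent of $n$.*

**Proof.** Let $\alpha,\nu,\nu'\in\Lambda\setminus0$, with $\alpha\notin\langle\nu,\nu'\rangle$, and let $\gamma\notin\Lambda$. Choose $\Lambda'$ of dimension $k_2$ containing $\nu,\nu',\gamma$ but not $\alpha$. Choose $a\in A(\Lambda')_\nu$ and $a'\in A(\Lambda')_{\nu'}$ with $\alpha(\sigma a)=\alpha(\sigma a')=1$.

Let $x\in L(\Lambda)\cap L(\alpha+\Lambda')$, and put $z=[a,x]-x=[a-\sigma a,x]$. By (6.2), $\chi(z)=0$, and for $w\in L_\gamma$,
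$$\chi([z,w])=-\chi([x,[a,w]])=\alpha(\sigma[a,w])\,\chi(x).$$
So $z\in Z'(\Lambda)$ whenever $\chi(x)=0$.

There are two consequences. First, the spaces $L_\alpha\cap\ker\chi$ all have the same image $Y$ modulo $Z'(\Lambda)$. Second, for every $x\in L_\alpha$,
$$[a',[a,x]]-[a',x]-[a,x]+x\in Z'(\Lambda),$$
and $\chi$ has the same value on the four vectors in this expression.

A functional on $L(\Lambda)/Z'(\Lambda)$ killing $Y$ and $H$ therefore has the form $\sum x_\alpha\mapsto\sum g(\alpha)\chi(x_\alpha)$, where $g$ satisfies the hypothesis of Lemma 3.3(ii). So $g$ is affine, and the functional kills $L'(\Lambda)$. Thus the image of $L'(\Lambda)$ lies in the sum of $Y$ and the image of $H$. This sum has bounded dimension, since $Z'(\Lambda)\supseteq A(\Lambda'')$ for any $\Lambda''\subseteq\Lambda$ of dimension $k_2$. ∎

### 6.3. Construction of the subalgebra

Fix $n>\max(c_1+1,\,2k_2+5,\,20)$ with $3\nmid n$. Fix $\Lambda_0$ of dimension $n$, and put $V=T/T_{\Lambda_0}$.

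Say that $x\in L_\alpha$, $\alpha\in\Lambda_0$, has *symbol* $u\in T$ if $\alpha(u)=0$ and $xv_\beta=\beta(u)v_{\alpha+\beta}$ for all $\beta$. This is the action of the derivation $e^\alpha u:e^\beta\mapsto\beta(u)e^{\alpha+\beta}$ of the group algebra $F[\Gamma]$. So the elements having symbols span a restricted subalgebra $\mathfrak k\supseteq T$, which acts on $F[\Lambda_0]\cong O_n$.

Apply Lemmas 6.2 and 6.3 to the hyperplanes of $\Lambda_0$ through $\alpha$. They show that the image of $\mathfrak k$ is spanned by *all* the $e^\alpha u$ with $u\in V$ and $\alpha(u)=0$.

If $x=\sum x_\alpha\in\mathfrak k$ has symbols $u_\alpha$, then $x\chi=\chi_{\sum u_\alpha}$. So $\mathfrak k=T\oplus\mathfrak p$, where $\mathfrak p=\mathfrak k\cap Z(\Lambda_0)$ is the stabilizer of $\chi$ in $\mathfrak k$. For $x\in\mathfrak p$ and $t\in T$,
$$x\chi_t=-\chi_{\sum\alpha(t)u_\alpha}.$$
Thus $\mathfrak p$ acts on $T$, trivially on $T_{\Lambda_0}$, and it induces $\mathfrak{sl}(V)$ on $V$.

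Let $\mathfrak p'$ be a minimal restricted subalgebra of $\mathfrak p$ mapping onto $\mathfrak{sl}(V)$. Every restricted $\mathfrak p'$-module of dimension at most $c_1$ is trivial, since its kernel still maps onto $\mathfrak{sl}(V)$. In $\mathfrak p'$ choose a torus $\mathfrak t$ mapping isomorphically onto the diagonal subalgebra, and weight vectors $e_{ij}$ lifting the matrix units.

Let $\Lambda\supseteq\Lambda_0$ have dimension at most $n+8$. The $\mathfrak p$-module $Z'(\Lambda)/Z(\Lambda)$ embeds in $F\oplus T$ and contains $T$. The module $L(\Lambda)/L'(\Lambda)$ embeds in $(F\oplus T)^*$. By Lemma 6.5 we conclude:

$(**)$ *The nontrivial $\mathfrak p'$-composition factors of $L(\Lambda)/Z(\Lambda)$ are $V$, exactly once, and $V^*$, at most once.*

If $V^*$ occurs for some $\Lambda_0+\langle\gamma\rangle$, call this subspace $\Lambda_1$. Otherwise put $\Lambda_1=\Lambda_0$. By (6.3) and $(**)$, for $\Lambda\supseteq\Lambda_1$ the nonzero $\mathfrak t$-weight spaces of $L(\Lambda)/Z(\Lambda)$ are those of $L(\Lambda_1)/Z(\Lambda_1)$.

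Let $L[\mu]$ be the $\mathfrak t$-weight space of weight $\mu\neq0$. It is the direct sum of its intersections with the spaces $L(\gamma+\Lambda_0)$. So there is a unique linear map
$$L[\mu]\longrightarrow\big(L(\Lambda_1)/Z(\Lambda_1)\big)[\mu]$$
which restricts to the quotient map on each of the sections $L(\Lambda)$ just considered. Let $B[\mu]$ be its kernel. It is spanned by elements of the subalgebras $Z(\Lambda_1+\langle\gamma\rangle)$. Put
$$B[0]=\{x\in L[0]\mid [x,B[\mu]]\subseteq B[\mu]\text{ for all }\mu\ne0\},\qquad L_{(0)}=\bigoplus_\mu B[\mu].$$
Any three of the spanning elements lie in one subalgebra $Z(\Lambda)$ with $\dim\Lambda\le n+4$. It follows that $L_{(0)}$ is a subalgebra. Similarly it contains $\mathfrak p$. By $(**)$, it is proper and satisfies hypothesis (a) of Theorem 5.1.

For (b), note that the image of $\mathfrak k$ contains $u(f)u'-u'(f)u$ for all $u,u'\in V$ and $f\in F[\Lambda_0]$. Take local coordinates $x_i$ dual to a weight basis $\partial_i$ of $V$. The choice $u=\partial_4$, $u'=\partial_3$, $f=x_1x_2x_4$ gives a field with leading term $x_1x_2\partial_3$. Choose weight vectors $y,w_1,w_2\in\mathfrak k$ with leading terms $x_1x_2\partial_3,\ \partial_1,\ \partial_2$. Then $[w_1,[w_2,y]]$ has leading term $\partial_3$. So it does not lie in $\mathfrak p$, and hence does not lie in $L_{(0)}$. This proves Theorem 6.1. ∎

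### 6.4. Completion of the proof of the Main Theorem

If $r=1$, then $\dim L\le7$ by (Q2). Otherwise apply Proposition 1.2. Alternative (A) is settled by Theorem 2.3.

In alternative (B), Theorems 6.1 and 5.1 provide an absolute constant $d_0$ such that $L$ is one of the Cartan type algebras in (2) whenever $d>d_0$. If $d\le d_0$, then Theorem 4.1 bounds $\dim L$ by an absolute constant. Take $N$ larger than this constant and 248. ∎
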